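\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\al}{\alpha}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\ph}{\varphi}
\newcommand{\vt}{\vartheta}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\fc}{\mathfrak{c}}

\begin{document}

\title{On the instability of the circular patch}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the disk is a nonlinearly unstable stationary patch of the gSQG equation, for every $\al\in(0,1)$ outside a countable set. For each $s\ge5$ there are smooth perturbations, arbitrarily small in $H^s$, whose $H^s$ norm becomes arbitrarily large. The same holds for the two-fold rotating patches near the disk.
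\end{abstract}

\section{Introduction}

We study the generalized surface quasi-geostrophic (gSQG) equation
\begin{equation}\label{gsqg}
\pa_t\theta+u\cdot\nabla\theta=0,\qquad u=-\nabla^\perp(-\Delta)^{-1+\frac\al2}\theta,\qquad x\in\mathbb R^2,
\end{equation}
which interpolates between the Euler equation ($\al=0$) and the SQG equation ($\al=1$). A patch is a solution of the form $\theta=1_{D(t)}$. Smooth patches exist for a short time by the work of Rodrigo \cite{Ro} and Gancedo \cite{Ga}; see also Gancedo--Patel \cite{GP}. Singularities can form when the patch touches a wall (Kiselev--Ryzhik--Yao--Zlato\v s \cite{KRYZ}) or another patch (Jeon--Zlato\v s \cite{JZ}).

The simplest global solutions are the stationary and the rotating ones. Hassainia--Hmidi \cite{HH} and Castro--C\'ordoba--G\'omez-Serrano \cite{CCG} found rotating patches (V-states) bifurcating from the disk. G\'omez-Serrano \cite{GS} constructed non-radial stationary patches by bifurcation from annuli, and Castro--Fern\'andez--Garc\'ia \cite{CFG} obtained smooth non-radial stationary solutions of SQG. On the other hand, G\'omez-Serrano--Park--Shi--Yao \cite{GPSY} showed that the disk is the only simply connected stationary patch with $C^1$ boundary.

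This raises the question of whether the disk is stable. It is stable in a weak norm, because area and angular momentum are conserved. In the norms of the local theory, the available results are on the side of stability. Perturbations of size $\ep$ remain small for a time $\ep^{-2}$, by Berti--Cuccagna--Gancedo--Scrobogna \cite{BCGS} for $1<\al<2$ and by Montalto--Murgante--Scrobogna \cite{MMS} for $0<\al<1$. There are quasi-periodic solutions near the disk, due to Hassainia--Hmidi--Masmoudi \cite{HHM} and G\'omez-Serrano--Ionescu--Park \cite{GIP}. For the half-plane, where waves escape to infinity, C\'ordoba--G\'omez-Serrano--Ionescu \cite{CGI} proved global stability when $1<\al<2$. In contrast, the computations of Dritschel \cite{Dr} and Dritschel--Constantin--Germain \cite{DCG} for $\al=0$ indicate that small disturbances of the disk eventually steepen.

We show that the disk is unstable for all $\al\in(0,1)$ with at most countably many exceptions. We are not aware of an earlier proof of this for any $\al>0$.

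The mechanism is the following. When $\al<1$, very short waves travel with the fluid particles, so they are amplified wherever the flow compresses the boundary. The obstacle is to produce a large compression with a small solution. This requires a wave pattern that is at rest with respect to the particles. The linear frequencies of the disk are explicit, and once $\al$ is fixed they leave nothing to tune. As in \cite{GS}, the way out is to find the right parameter, which here is the amplitude of a V-state. For a dense set of amplitudes, two high eigenmodes of the V-state beat in resonance with the particles. Their second order drift then creates an attracting orbit on the boundary. We must also rule out other resonances at the same amplitude, and we do so using the analytic dependence on $\al$.

Several ideas come from earlier work. The passage from Lagrangian deformation to growth of norms is due to Koch \cite{Ko}; see also Alazard--Said \cite{AS}. Growth caused by an attractor of the transport part of an equation appears in Colin de Verdi\`ere--Saint-Raymond \cite{CS}. The closest result is that of Maspero--Murgante \cite{MM} for a quasilinear fractional Schr\"odinger equation. There the attractor is also generated by two modes, but the resonance is already present at the zero solution. The form of our statement goes back to Colliander--Keel--Staffilani--Takaoka--Tao \cite{CKSTT}.

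\subsection{The equations}

Let $0<\al<1$. The stream function $\psi=G*1_D$ is of class $C^1$, where
\[
G(x)=c_\al|x|^{-\al},\qquad c_\al=\frac{\Gamma(\al/2)}{2^{2-\al}\pi\,\Gamma(1-\al/2)},
\]
and $u(z)=\oint_{\pa D}G(z-z')\,dz'$.

Fix a smooth, positively oriented reference curve $z_0(\ph)$, $\ph\in\mathbb R/2\pi\Z$. Let $J=|z_0'|$, and let $\mathbf t$, $\mathbf n$, $\kappa$ be its unit tangent, outer normal and curvature. Nearby points are written as $z=z_0(\ph)+y\,\mathbf n(\ph)$. With $I=J(y+\kappa y^2/2)$, the coordinates $(I,\ph)$ preserve area. We describe $\pa D$ as a graph $I=f(\ph)$ and call its points $z_f(\ph)$. In a frame rotating with angular velocity $\Omega$, the patch equation is
\begin{equation}\label{eq}
\pa_tf=\pa_\ph\Psi[f],\qquad \Psi[f]=\psi(z_f)+\Omega Y[f],\qquad Y[f]=\tfrac12|z_f|^2 .
\end{equation}
The particles on the boundary obey $\dot\ph=V[f]$, where $V[f]=-\pa_I(\psi+\frac\Omega2|z|^2)|_{z_f}$. The linearization is
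\begin{equation}\label{lin}
D\Psi[f]=-V[f]+K[f],\qquad K[f]r(\ph)=\int G\big(z_f(\ph)-z_f(\ph')\big)r(\ph')\,d\ph' .
\end{equation}
When $z_0$ is the unit circle we write $x$ for $\ph$ and speak of polar coordinates. The boundary is then $\sqrt{1+2f(x)}\,e^{ix}$.

Let $w=\ph'-\ph\in[-\pi,\pi]$, and let $y,y'$ be the heights of the graph at $\ph,\ph'$. The quantities $(z_0(\ph)-z_0(\ph'))\cdot\mathbf n(\ph)$ and $|\mathbf n(\ph)-\mathbf n(\ph')|^2$ are $O(w^2)$, and $\mathbf t(\ph)\cdot\mathbf n(\ph')=O(w)$. Therefore
\begin{align}
|z_f(\ph)-z_f(\ph')|^2&=w^2m+(y'-y)^2,\label{dist}\\
V[f]&=c_\al\int_{-\pi}^{\pi}|w|^{-\al}\Big(m+\frac{(y'-y)^2}{w^2}\Big)^{-\al/2}\big(m_1+w\,m_2\,\pa_{\ph'}y'\big)\,dw+m_3.\label{Vform}
\end{align}
Here $m,m_1,m_2$ are smooth functions of $(\ph,w,y,y')$, $m_3$ is a smooth function of $(\ph,y)$, and $m=J^2$, $m_1=1$ at $w=y=y'=0$.

\subsection{Functional spaces}

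We write $\|\cdot\|_\sigma$ for the norm of $H^\sigma(\mathbb R/2\pi\Z)$, $\langle f,g\rangle=\int fg$ for the bilinear pairing, and $\langle f\rangle$ for the mean. By \eqref{lin}--\eqref{Vform}, $V$ and $\Psi$ are smooth maps from a neighbourhood of $0$ in $H^{\sigma+1}$ to $H^\sigma$, for $\sigma\ge1$. For smooth $f$, the operator $K[f]$ is symmetric, and it is a classical pseudodifferential operator of order $\al-1$.

We use the local theory \cite{Ga,GP,MMS} in its standard form: a smooth initial graph has a unique smooth evolution, which continues for as long as the graph remains small in $H^3$.

\subsection{Theorems and outline of the proofs}

Both statements are in polar coordinates, with $\Omega=0$.

\begin{theorem}\label{main}
There is a countable set $\mathcal E$ with the following property. Let $\al\in(0,1)\setminus\mathcal E$, $s\ge5$ and $\eta,N>0$. Then there are $T>0$ and a smooth solution $f$ of \eqref{eq} on $[0,T]$ such that
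\[
\|f(0)\|_s<\eta,\qquad \sup_{0\le t\le T}\|f(t)\|_3<\eta,\qquad \|f(T)\|_s>N .
\]
\end{theorem}

This is the case $\delta=0$ of the next theorem, in which $f_\delta=\delta\cos2x+O(\delta^2)$ is the branch of two-fold V-states.

\begin{theorem}\label{main2}
For $\al\in(0,1)\setminus\mathcal E$ there is $\delta_0>0$ such that the following holds for all $0\le\delta<\delta_0$, $s\ge5$ and $\eta,N>0$. There are $T>0$ and a smooth solution $f$ on $[0,T]$ such that
\[
\|f(0)-f_\delta\|_s<\eta,\qquad \sup_{0\le t\le T}\ \inf_{x_0}\|f(t)-f_\delta(\cdot+x_0)\|_3<\eta,\qquad \|f(T)\|_s>N .
\]
\end{theorem}

\begin{rem}
The set $\mathcal E$ is not explicit. The theorems do not assert that a single solution is unbounded or becomes singular. The method does not apply to $\al\ge1$, where short waves outrun the particles.
\end{rem}

Section \ref{proof} contains the proof. The appendices collect the properties of the linear frequencies and a lemma on analytic curves.

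\section{Proof of the theorems}\label{proof}

The argument has six steps.
\begin{enumerate}
\item The V-states depend analytically on $(\al,\delta)$, up to and including $\al=0$.
\item Their eigenfrequencies are simple and obey a Bohr--Sommerfeld rule.
\item The drift produced by two high modes has a nonzero resonant part.
\item For $\al\notin\mathcal E$, a dense set of amplitudes $\delta$ has this resonance and no harmful one.
\item At such an amplitude, a two-frequency approximate solution of size $\ep$ is accurate on the time scale $\ep^{-2}$.
\item On that time scale the boundary is compressed, and a short wave is amplified.
\end{enumerate}

For the unit circle and $\Omega=0$ one has $V[0]=\Lambda_1$ and $K[0]e^{iax}=\Lambda_{|a|}e^{iax}$ (see \cite{HH,GS}), where
\begin{equation}\label{Lambda}
\Lambda_a=\kappa_\al\frac{\Gamma(a+\al/2)}{\Gamma(a+1-\al/2)},\qquad \kappa_\al=\frac{\Gamma(1-\al)}{2^{1-\al}\Gamma(1-\al/2)^2}.
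\end{equation}
We set $\omega_a=a\Lambda_a$. This is the frequency of the mode $a$ as seen by a particle.

\subsection{Step 1}

The existence of the branch is known \cite{HH,CCG}. We need its dependence on the parameters.

\begin{lemma}\label{vstates}
Let $\al_1<1$. For $0\le\al\le\al_1$ and $|\delta|$ small there is a stationary solution $f_\delta(x)=\delta\cos2x+O(\delta^2)$ of \eqref{eq} in polar coordinates, with $\Omega=\Omega_\delta=\Lambda_1-\Lambda_2+O(\delta)$. It is even, $\pi$-periodic and of mean zero. Both $f_\delta(x)$ and $\Omega_\delta$ are real analytic in $(x,\al,\delta)$. For $\al=0$ these are the Kirchhoff ellipses.
\end{lemma}

\begin{proof}
Put $\rho=\frac12\log(1+2f)$ and $v=\rho(x+w)-\rho(x)$. In logarithmic polar coordinates,
\[
c_\al^{-1}\psi(z_f(x))=e^{(2-\al)\rho(x)}\Big(C(\al)+\int_{-\pi}^\pi\!\int_0^1 v\,e^{2\sigma v}\,|e^{\sigma v+iw}-1|^{-\al}\,d\sigma\,dw\Big),
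\]
with $C$ analytic for $|\al|<1$. The integrand is $w|w|^{-\al}$ times an analytic function of $v/w$ that vanishes at $0$. We have $\|v/w\|_{L^\infty}\lesssim\|f\|_2$ and $\|v/w\|_2\lesssim|w|^{-1}\|f\|_2$. By the Moser inequality, the right hand side is an analytic map of $(\al,f)$, from a neighbourhood of $[0,\al_1]\times\{0\}$ in $\mathbb C\times H^2$ to $H^2$.

At $\al=0$ this map equals the area, which does not depend on $x$. Since $\al c_\al$ is analytic, $\Psi-\langle\Psi\rangle$ is analytic at $\al=0$ too, and there it is the Euler functional. A similar cancellation holds for $V$.

The linearization at $f=0$ is the multiplier $\Omega-\Lambda_1+\Lambda_{|a|}$. At $\Omega=\Lambda_1-\Lambda_2$ it is invertible on the even modes $|a|\ge4$. The Lyapunov--Schmidt reduction gives these modes as an analytic function of $\al$, $\Omega$ and the component of $f$ in $\operatorname{span}(\cos2x,\sin2x)$. This function commutes with rotations, so $f$ is also jointly analytic in $x$; this is Angenent's parameter trick \cite{An}.

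For the component $\delta\cos2x$, the reduced equation is scalar by reflection symmetry. It is divisible by $\delta$, and the quotient has nonzero derivative in $\Omega$. This determines $\Omega_\delta$. The last claim follows by uniqueness.
\end{proof}

From now on the reference curve $z_0$ is the boundary of this V-state, unless we say otherwise. In the rotating frame its particles have angular velocity $\Lambda_2+O(\delta)>0$. We choose the parameter $\ph$ so that $z_0(0)$ is real and positive and
\[
V[0]=\nu\quad\text{is constant},\qquad \nu=\tfrac12\omega_2\ \text{ at }\delta=0 .
\]
Then $z_0(\ph+\pi)=-z_0(\ph)$ and $z_0(-\ph)=\overline{z_0(\ph)}$, and $z_0$ is analytic in $(\ph,\al,\delta)$. The principal symbol of $K[0]$ is $g(\ph)|\zeta|^{\al-1}$, with $g=\kappa_\al J^{-\al}$. Define
\[
\gamma=\frac{\langle g\rangle}{2\nu},\qquad \tau(\ph)=\int_0^\ph\frac{g}{\langle g\rangle},\qquad \cI=\int_0^{2\pi}J^{-4-\al}e^{2i\tau}\,d\ph .
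\]
Changing the sign of $\delta$ rotates the patch by $\pi/2$, so $\gamma$ is even in $\delta$. Hence
\[
\gamma=\gamma_0(\al)+\gamma_2(\al)\delta^2+O(\delta^4),\qquad \cI=\cI_1(\al)\delta+O(\delta^2),
\]
with coefficients analytic on $[0,1)$.

For $\al=0$ we have $z_0=(A_+\cos\ph,A_-\sin\ph)$ and $\nu=(A_++A_-)^{-2}$, where $A_\pm=1\pm\delta+O(\delta^2)$ and $A_+A_-=1$. This gives $\gamma_2(0)=1$ and $\cI_1(0)=4\pi$. Together with Lemma \ref{freq}, it follows that the set
\[
\mathcal E_0=\{\al\in(0,1):\ \gamma_2\cI_1=0,\ \text{ or }\ \omega_a/\omega_2\in\Z\ \text{ for some even }a\ge4\}
\]
is countable.

\subsection{Step 2}

In Steps 2 to 5 all graphs are $\pi$-periodic and have mean zero. Let
\[
A=\nu-K[0],\qquad L=-\pa_\ph A,\qquad Q(r,r')=\langle Ar,r'\rangle .
\]
At $\delta=0$ we have $Le^{ia\ph}=-i(a\nu-\omega_a)e^{ia\ph}$ for $a>0$. By Lemma \ref{freq}, $a\nu-\omega_a$ vanishes at $a=2$ and increases for $a\ge2$.

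The operators $L$ form an analytic family with domain $H^1$ and compact resolvent \cite{Ka}. For small $\delta$, $L^2$ therefore splits into invariant subspaces $E_0\oplus E_1$, close to the spans of the modes $|a|=2$ and $|a|\ge4$. They are orthogonal both for $Q$ and for the symplectic form $\langle\pa_\ph^{-1}r,r'\rangle$. On $E_1$ the form $Q$ is equivalent to the $L^2$ product, and $L$ is skew-adjoint for it. So $E_1$ has a basis $e_a,\bar e_a$, $a=4,6,\dots$, with
\[
Le_a=-i\lambda_ae_a,\qquad 0<\lambda_4\le\lambda_6\le\dots,\qquad Q(e_a,\bar e_a)=1 .
\]
For real $r\in E_1$ we have $r=\sum(c_ae_a+\bar c_a\bar e_a)$, with $c_a=Q(r,\bar e_a)$. By duality and interpolation,
\begin{equation}\label{action}
\end{equation}
\begin{equation}\label{act}
\sum_a\lambda_a^{-1}|c_a|^2\simeq\|r\|_{-1/2}^2 .
\end{equation}

For $\delta\ne0$, rotation invariance gives the nonzero odd element $e_0=\pa_\ph Y[0]$ of $\ker L$. As $L$ is Hamiltonian, its spectrum on $E_0$ is $\{0\}$. We complete $e_0$ to a basis of $E_0$ with an even function $e_1$. Then $\langle Y[0],e_1\rangle\neq0$, while $\langle Y[0],\cdot\rangle$ vanishes on $E_1$.

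For large $\lambda$, let $\xi(\ph,\lambda)$ be the large root of $\nu\xi-g\xi^\al=\lambda$, and let $\bar\xi(\lambda)$ be its mean. Thus $\xi=\lambda/\nu+O(\lambda^\al)$, and the $\ph$-derivatives of $\xi$ are $O(\lambda^\al)$. Put $\xi_a=\xi(\cdot,\lambda_a)$ and $D=-i\pa_\ph$.

\begin{prop}\label{spec}
Let $\al$ lie in a compact subset of $(0,1)$ and let $|\delta|$ be small. The $\lambda_a$ are simple and analytic in $(\al,\delta)$. The $e_a$ can be chosen analytic, with $e_a(-\ph)=\bar e_a(\ph)$. Moreover, uniformly in the parameters:
\begin{enumerate}
\item[(i)] the part of $e_a$ with frequencies outside $[a/2,2a]$ is $O(a^{-\infty})$ in every $H^\sigma$;
\item[(ii)] $e_a=\beta_a\exp(i\int_0^\ph\xi_a)+O(a^{\al-1})$ in $L^\infty$, with $|\beta_a|\simeq1$, and $\|(D-a)e_a\|_0\lesssim a^\al$;
\item[(iii)] $\bar\xi(\lambda_a)=a+O(a^{\al-1})$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $DAe=\lambda e$, with $\|e\|_0=1$ and $\lambda$ large. The operator $DA-\lambda$ is elliptic with parameter $\lambda$ outside the frequencies $|\nu\zeta-\lambda|\le\lambda/4$. A parametrix shows that $e$ is concentrated on $|\nu\zeta-\lambda|\le\lambda/3$, up to $O(\lambda^{-\infty})$.

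Near this range the symbol of $DA-\lambda$ is, up to $O(\lambda^{\al-1})$,
\[
\nu\zeta-g\zeta^\al-\lambda=b(\ph,\zeta)\,(\zeta-\xi),\qquad b=\nu-g\,\frac{\zeta^\al-\xi^\al}{\zeta-\xi}.
\]
All derivatives $\pa_\zeta^l\pa_\ph^{l'}(b-\nu)$ are $O(\lambda^{\al-1-l})$. After a frequency cutoff in $b-\nu$, the operator $\operatorname{Op}(b)$ is invertible on $L^2$. The error in composing it with $D-\xi$ is $O(\lambda^{\al-2}\lambda^\al)$. Consequently
\[
\|(D-\xi)e\|_0\lesssim\lambda^{\al-1}.
\]
So $e\exp(-i\int_0^\ph\xi)$ is constant up to $O(\lambda^{\al-1})$. By $\pi$-periodicity, $\bar\xi(\lambda)$ is within $O(\lambda^{\al-1})$ of an even integer.

Two eigenfunctions attached to the same integer would be almost parallel, so they could not be $Q$-orthogonal. Hence the large eigenvalues are simple and lie in disjoint windows. By continuity from $\delta=0$, the integer attached to $\lambda_a$ is $a$. This proves (i)--(iii).

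The finitely many remaining eigenvalues are simple for small $\delta$. Analyticity and the reflection symmetry follow from simplicity.
\end{proof}

It is convenient to measure frequencies in the frame of the particles, in units of $2\nu$:
\[
\mu_a=\frac{a\nu-\lambda_a}{2\nu},\qquad\text{so that}\quad \mu_a=\frac{\omega_a}{\omega_2}\ \text{ at }\delta=0 .
\]
For real $a$, let $M(a)=\langle g\xi^\al\rangle/2\nu$, evaluated at the $\lambda$ for which $\bar\xi(\lambda)=a$. Averaging the equation for $\xi$ and using (iii), we get
\begin{equation}\label{mu}
\mu_a=M(a)+O(a^{\al-1}),\quad M(a)=\gamma a^\al\big(1+O(a^{\al-1})\big),\quad M'(a)=\al\gamma a^{\al-1}\big(1+O(a^{\al-1})\big).
\end{equation}

\subsection{Step 3}

Fix even integers $j>k\ge4$ and set
\[
p=j-k,\qquad n=p-2,\qquad \bl=(\lambda_j,\lambda_k),\qquad \Phi=\mu_j-\mu_k-1 .
\]
Then $n\nu-\lambda_j+\lambda_k=2\nu\Phi$. Thus $\Phi=0$ says that the pattern $e^{i(n\ph-(\lambda_j-\lambda_k)t)}$ moves with the particles.

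With angles $\vt=(\vt_1,\vt_2)$, let
\[
U_1=e_je^{-i\vt_1}+e_ke^{-i\vt_2}+\text{c.c.},\qquad v_1=DV\,U_1,\qquad (\nu\pa_\ph+\bl\cdot\pa_\vt)u_1=-v_1 .
\]
Derivatives of $V$ and $\Psi$ are taken at $f=0$, and $u_1$ has the same harmonics in $\vt$ as $v_1$. Next, let
\[
\hat U=\big(-i(\lambda_j-\lambda_k)-L\big)^{-1}\pa_\ph D^2\Psi(e_j,\bar e_k),
\]
and let $\hat v$ be the coefficient of $e^{-i(\vt_1-\vt_2)}$ in $v_1\pa_\ph u_1$. The resonant coefficient of the drift is
\begin{equation}\label{c}
\fc=\Big\langle e^{-in\ph}\big(D^2V(e_j,\bar e_k)+DV\,\hat U+\hat v\big)\Big\rangle .
\end{equation}
It is defined when $\lambda_j,\lambda_k\notin2\nu\Z$ and $\lambda_j-\lambda_k$ is not one of the $\lambda_a$.

\begin{defi}\label{res}
An amplitude $\delta>0$ is \emph{resonant} for $\al$ if, for some $j,k$:
\begin{enumerate}
\item[(R1)] $\Phi(\al,\cdot)$ vanishes and changes sign at $\delta$;
\item[(R2)] $\lambda_j\notin\nu\Z$;
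\item[(R3)] $l\cdot\bl\ne0$ and $l\cdot\bl\neq\pm\lambda_a$, for all $a$ and all $l\in\Z^2$ with $2\le|l_1|+|l_2|\le50$;
\item[(R4)] $\lambda_a+\lambda_b\notin\{\lambda_j,\lambda_k\}$ for all $a,b$;
\item[(R5)] $\fc\ne0$.
\end{enumerate}
\end{defi}

\begin{lemma}\label{coupling}
Let $j\to\infty$ with $p\simeq j^{1-\al}$, along parameters at which $\Phi=0$. Suppose that $\operatorname{dist}(\lambda_j,2\nu\Z)$ and $\operatorname{dist}(n\nu,\{\lambda_a\})$ are bounded below. Then $|\fc|\gtrsim j^{1+\al}(|\cI|-o(1))$.
\end{lemma}

\begin{proof}
The term $(y'-y)^2$ in \eqref{dist} and \eqref{Vform} does not contribute to first variations. After integrating the term with $m_2$ by parts, $DV$ is a multiplication operator plus an operator whose kernel is $|w|^{-\al}$ times a smooth function. Similarly, $DK\,r$ has kernel $|w|^{-\al}$ times a smooth linear combination of $r(\ph)$ and $r(\ph')$.

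Now $\|e_a\|_{L^\infty}\lesssim1$ and $\|e_a\|_1\lesssim a$. So \eqref{lin} gives $\|D^2\Psi(e_j,\bar e_k)\|_1\lesssim j$. By the hypotheses, $\|\hat U\|_0\lesssim j$. Since $\lambda_k\equiv\lambda_j$ modulo $2\nu$, also $\|\pa_\ph u_1\|_0\lesssim j$. The last two terms of \eqref{c} are therefore $O(j)$.

In the second variation of \eqref{Vform}, only the term $(y'-y)^2/w^2$ carries more than one derivative. Write $\Delta_we=e(\cdot+w)-e$ and recall that $y=f/J+O(f^2)$. In $L^1$ we get
\[
D^2V(e_j,\bar e_k)=-\al c_\al J^{-4-\al}\int_{-\pi}^\pi\frac{\Delta_we_j\,\overline{\Delta_we_k}}{|w|^{2+\al}}\,dw+O(j).
\]
By Proposition \ref{spec}(ii), $\|e_a(\cdot+w)-e^{iaw}e_a\|_0\lesssim|w|a^\al$. Also $\|\Delta_we_a\|_0\lesssim\min(1,a|w|)$ and $k/j\to1$. Rescaling $w$ by $j$ and using dominated convergence, the integral equals
\[
j^{1+\al}\Big(e_j\bar e_k\int_{\mathbb R}\frac{|e^{iw}-1|^2}{|w|^{2+\al}}\,dw+o(1)\Big)\qquad\text{in }L^1 .
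\]

It remains to find the phase of $e_j\bar e_k$. By \eqref{mu}, $\Phi=0$ implies $\al\gamma pj^{\al-1}\to1$. Subtracting the equations for $\xi_j$ and $\xi_k$, we obtain
\[
\xi_j-\xi_k=n+\frac g\nu\,\al pj^{\al-1}+o(1)=n+\frac{2g}{\langle g\rangle}+o(1).
\]
Hence $e^{-in\ph}e_j\bar e_k=\beta_j\bar\beta_ke^{2i\tau}+o(1)$, and the lemma follows.
\end{proof}

\subsection{Step 4}

\begin{prop}\label{dense}
There is a countable set $\mathcal E\supset\mathcal E_0$ such that, for $\al\in(0,1)\setminus\mathcal E$, the resonant amplitudes are dense in some interval $(0,\delta_0)$.
\end{prop}

\begin{proof}
Fix $\al_*\notin\mathcal E_0$. Choose $\delta_0=\delta_0(\al_*)>0$ so that the following hold for $\al$ near $\al_*$:
\begin{itemize}
\item Steps 1 and 2 apply for $|\delta|\le3\delta_0$;
\item $\pa_\delta\gamma\ne0$ and $\cI\ne0$ for $0<\delta\le2\delta_0$;
\item $\log\gamma(\al_*,\cdot)$ oscillates by less than $1/2$ on $[0,2\delta_0]$.
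\end{itemize}
Let $\mathcal J\subset(0,\delta_0)$ be an open interval with rational endpoints and midpoint $\delta_1/2$. We shall prove:

\smallskip
\noindent\emph{Claim. All but finitely many $\al$ in a neighbourhood of $\al_*$ have a resonant amplitude in $\mathcal J$.}
\smallskip

Given the claim, consider for each $\mathcal J$ the set of $\al_*\notin\mathcal E_0$ with $\mathcal J\subset(0,\delta_0(\al_*))$ that have no resonant amplitude in $\mathcal J$. Its points are isolated, so it is countable. We let $\mathcal E$ be the union of these sets and $\mathcal E_0$.

\medskip
\noindent\emph{The resonant curve.} Take $j$ large and even. Take $p$ even with $\al_*\gamma(\al_*,\delta_1/2)\,p\,j^{\al_*-1}=1+o(1)$, and put $k=j-p$. We work in the rectangle
\[
\al=\al_*+\frac{\varsigma}{\log j},\qquad |\varsigma|\le1,\qquad 0\le\delta\le\delta_1 .
\]
There $p\simeq j^{1-\al}$, and \eqref{mu} gives
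\begin{equation}\label{Phi}
\Phi+1=\al\gamma p\,j^{\al-1}\big(1+O(j^{-\beta})\big)=e^\varsigma\frac{\gamma(\al_*,\delta)}{\gamma(\al_*,\delta_1/2)}+o(1),\qquad \beta=\min(\al,1-\al).
\end{equation}
So $\Phi$ has opposite signs at $\varsigma=\pm1$. Lemma \ref{curve} provides a path $\cC\subset\{\Phi=0\}$ from $\delta=0$ to $\delta=\delta_1$.

By \eqref{Phi}, $\cC$ is within $o(1)$ of a strictly monotone curve $\varsigma=\varsigma(\delta)$ that vanishes at $\delta_1/2$. This has two consequences. The values of $\al$ at the two ends of $\cC$ differ by at least $c/\log j$, with $c>0$ independent of $j$. Also, every $\al$ close enough to $\al_*$ is attained on $\cC$ with $\delta\in\mathcal J$.

For fixed $j$, only finitely many of the equalities forbidden in (R2)--(R4) can occur in the rectangle. The coefficient $\fc$ becomes analytic after multiplication by finitely many divisors of the same kinds. By Lemma \ref{curve}, the claim follows once we show that, for large $j$, none of these equalities holds identically on $\cC$, and that $\fc\not\equiv0$ on $\cC$.

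On $\cC$, \eqref{Phi} gives $\gamma=(\al p)^{-1}j^{1-\al}(1+O(j^{-\beta}))$. Therefore
\begin{equation}\label{onC}
\mu_a=\frac jp\,\frac{(a/j)^\al}{\al}\big(1+O(j^{-\beta}+a^{\al-1})\big).
\end{equation}
We use the following observation repeatedly. Suppose a quantity is constant on $\cC$ and equals $\frac jp\,h(\al)(1+O(\varrho))$, where $h>0$ and $\pa_\al\log h\le-\Theta<0$. Comparing the two ends of $\cC$, we get
\begin{equation}\label{obs}
\Theta\lesssim\varrho\log j .
\end{equation}
In particular, this is impossible if $\Theta=1$ and $\varrho$ is a negative power of $j$.

\medskip
\noindent\emph{Condition (R2).} If it fails identically, $\mu_j$ is constant on $\cC$. This contradicts \eqref{obs} with $h=1/\al$.

\medskip
\noindent\emph{Condition (R3).} We may assume $\sigma=l_1+l_2\ge0$. On $\cC$ we have $l\cdot\bl=\sigma\lambda_j-l_2n\nu\ne0$. Suppose that $|l\cdot\bl|=\lambda_a$ identically.

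If $\sigma\ge2$, then $a/j=\sigma+o(1)$ and $\sigma\mu_j-\mu_a$ is constant. This contradicts \eqref{obs} with $h=(\sigma-(a/j)^\al)/\al$.

If $\sigma=0$, then $a\simeq p$ and $\mu_a$ is constant. This contradicts \eqref{obs} with $h=(a/j)^\al/\al$.

If $\sigma=1$, then $l_2\notin\{0,1\}$. By \eqref{mu}, $\mu_j-\mu_{j-l_2p}=l_2+o(1)$, that is, $l\cdot\bl=\lambda_{j-l_2p}+o(1)$. The eigenvalues are separated, so $a=j-l_2p$. At the end $\delta=0$ of $\cC$ the equality reads
\[
\omega_{j-l_2p}=(1-l_2)\,\omega_j+l_2\,\omega_{j-p}.
\]
This contradicts the strict concavity of $\omega$.

\medskip
\noindent\emph{Condition (R4).} Suppose that $\lambda_a+\lambda_b=\lambda_j$ on $\cC$, with $a\le b<j$. The case of $\lambda_k$ is the same. Then
\[
\mu_a+\mu_b-\mu_j=q,\qquad q=\tfrac12(a+b-j)\in\Z .
\]
By \eqref{mu}, $b\ge j/3$ and $|q|\lesssim a^\al+(a+|q|)j^{\al-1}$. Hence $|q|\lesssim a^\al$.

Put $x_1=a/j$ and $x_2=b/j<1$. Then $x_1\le0.6$ and $x_2=1-x_1(1+O(a^{\al-1}))$. If $a$ exceeds a large constant $a_0$, it follows that $x_1^\al+x_2^\al-1\simeq x_1^\al$. Estimating $\mu_b-\mu_j$ through $M'$, we find
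\[
q=\frac jp\,h(\al)\big(1+O(a^{-\beta})\big),\qquad h=\frac{x_1^\al+x_2^\al-1}{\al},\qquad \pa_\al\log h\le-1-\log\frac ja .
\]
So \eqref{obs} gives $1+\log(j/a)\lesssim a^{-\beta}\log j$. This is false for $a\ge\sqrt j$ when $j$ is large. It is also false for $a_0\le a\le\sqrt j$ when $a_0$ is large.

If $a<a_0$, then $j-b=O(1)$ and $\mu_a=q+o(1)$. At the end $\delta=0$ this says that $\omega_a(\al_*)/\omega_2(\al_*)$ is within $o(1)$ of an integer. That is impossible because $\al_*\notin\mathcal E_0$.

\medskip
\noindent\emph{Condition (R5).} We need one point of $\cC$ with $\delta\ge\delta_1/2$ at which Lemma \ref{coupling} applies. Let
\[
S=\tfrac12\big(\bar\xi(n\nu)-n\big)=\frac{\langle g\,\xi(\cdot,n\nu)^\al\rangle}{2\nu}.
\]
This is a smooth function of $(\al,\delta)$ with gradient $O(p^\al\log j)$. By Proposition \ref{spec}(iii),
\[
\operatorname{dist}(n\nu,\{\lambda_a\})\gtrsim\operatorname{dist}(S,\Z)-o(1).
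\]

On $\cC$ we have $S=\frac{j}{\al p}(n/j)^\al(1+o(1))$. On the final part of $\cC$, where $\delta\ge\delta_1/2$, the factor $(n/j)^\al$ changes by a fixed ratio. So $S$ changes there by at least $cp^\al$. Hence this part contains an arc on which $\operatorname{dist}(S,\Z)\ge1/4$ and $S$ changes by $1/2$. Between the ends of the arc,
\[
|\Delta\al|+|\Delta\delta|\gtrsim p^{-\al}/\log j .
\]

Since $|\pa_\delta\gamma|\gtrsim1$ there, the formula for $\gamma$ on $\cC$ gives $|\Delta\delta|\lesssim|\Delta\al|\log j+j^{-\beta}$. Now $p^{-\al}\simeq j^{-\al(1-\al)}$ and $\al(1-\al)<\beta$. We conclude that
\[
|\Delta\al|\gtrsim p^{-\al}/\log^2j\gg j^{-\beta}.
\]
By \eqref{onC}, $\mu_j$ changes along the arc by at least $c\,j^\al p^{-\al}/\log^2j$, which tends to infinity. So $\mu_j\in\Z+\frac12$ at some point of the arc. Both hypotheses of Lemma \ref{coupling} hold at that point, and $|\cI|\gtrsim1$. Therefore $\fc\ne0$ there.
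\end{proof}

\subsection{Step 5}

Fix $\al$, a resonant amplitude $\delta_*<\delta_0$, and the corresponding $j,k$. Fix also $s\ge5$, $N>0$ and a small $\eta>0$. Constants may now depend on all of these. We argue by contradiction and assume:

\begin{quote}
(H) In polar coordinates, every smooth solution with $\|f(0)-f_{\delta_*}\|_s<\eta$ satisfies $\|f(t)\|_s\le N$ for as long as it stays within $\eta$, in $H^3$, of the rotations of $f_{\delta_*}$.
\end{quote}

Conditions (R2)--(R5) are open. The constructions below are therefore uniform for $\delta$ near $\delta_*$.

\begin{lemma}\label{approx}
There are $U=\sum_{i=1}^{50}\ep^iU_i(\ph,\vt)$, $\bl^\ep=\bl+O(\ep^2)$ and $\Omega^\ep=\Omega_\delta+O(\ep^2)$, continuous in $\delta$, such that $U(\ph,\bl^\ep t)$ solves \eqref{eq} with $\Omega=\Omega^\ep$, up to an error $O(\ep^{51})$ in every $H^\sigma$. The term $U_1$ is as in Step 3, and $\hat U$ is the coefficient of $e^{-i(\vt_1-\vt_2)}$ in $U_2$.
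\end{lemma}

\begin{proof}
We look for real $U_i$ that are even under $(\ph,\vt)\mapsto(-\ph,-\vt)$. They will be trigonometric polynomials in $\vt$ of degree at most $i$, whose harmonics have the parity of $i$. At order $\ep^i$ the equation is
\[
(\bl\cdot\pa_\vt-L)U_i+\bl^{(i-1)}\cdot\pa_\vt U_1-\Omega^{(i)}e_0=R_i,
\]
where $R_i$ is known, smooth, odd and of mean zero in $\ph$.

On the harmonics with $|l_1|+|l_2|\ge2$ the operator is invertible by (R3).

On the harmonic $e^{-i\vt_1}$ the only obstruction is the component along $e_j$. It is purely imaginary because $R_i$ is odd, and a real choice of $\bl^{(i-1)}$ removes it. The harmonic $e^{-i\vt_2}$ is treated in the same way.

On the zero harmonic, the $E_0$ component of $R_i$ is odd and so is a multiple of $e_0$. It is removed by $\Omega^{(i)}$.

By parity, only corrections of even order occur.
\end{proof}

\begin{prop}\label{stab}
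Assume (H) and fix $T_0>0$. For $\ep$ and $|\delta-\delta_*|$ small, the solution of \eqref{eq} with $\Omega=\Omega^\ep$ and datum $U(\cdot,0)$ exists on $[0,T_0\ep^{-2}]$. On this interval it satisfies $\|f-U(\cdot,\bl^\ep t)\|_3\lesssim\ep^3$.
\end{prop}

\begin{proof}
Let $r=f-U$. We work on an interval on which $\|r\|_{-1/2}\le\ep^{46}$ and the solution is $\eta$-close in the sense of (H). There $\|r\|_s\lesssim1$. Since $s\ge5$, interpolation gives
\[
\|r\|_2^2\lesssim\|r\|_{-1/2}^{12/11},\qquad \|r\|_3\lesssim\|r\|_{-1/2}^{4/11}.
\]
It is thus enough to improve the bound $\ep^{46}$. We have
\[
\pa_tr=L(t)r+h,\qquad L(t)=-\pa_\ph(A+B),\qquad \|h\|_{-1/2}\lesssim H:=\ep^{46\cdot12/11}.
\]
Here $B=\ep B_1(\bl^\ep t)+O(\ep^2)$ is a symmetric pseudodifferential operator of order zero, and $B_1(\vt)$ is linear in $e^{\pm i\vt_1},e^{\pm i\vt_2}$. All norms in the rest of this proof are in $H^{-1/2}$.

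\medskip
\noindent\emph{The zero modes.} By rotation invariance, $\tilde e_0=\pa_\ph Y[U]=e_0+O(\ep)$ solves $\pa_t\tilde e_0=L(t)\tilde e_0$ up to $O(\ep^{51})$. The linearized flow preserves the symplectic form. Hence $\ell=\langle Y[U],r\rangle$ satisfies $|\dot\ell|\lesssim H$, and so $|\ell|\lesssim\ep^{-2}H$.

Decompose $r=b_0\tilde e_0+b_1e_1+r_1$, with $r_1\in E_1$. Since $\langle Y[U],\tilde e_0\rangle=0$,
\[
|b_1|\lesssim|\ell|+\ep\|r_1\| .
\]
The $e_0$ component of the equation gives
\[
|\dot b_0|\lesssim|b_1|+\ep\|r_1\|+H .
\]
In the $E_1$ component, $b_1$ and $\dot b_0$ appear only through $b_1(L(t)-L)e_1$ and $\dot b_0(\tilde e_0-e_0)$. The coefficients $c_a=Q(r_1,\bar e_a)$ therefore obey
\begin{equation}\label{ca}
\dot c_a=-i\lambda_ac_a-i\lambda_a\langle Br_1,\bar e_a\rangle+Q(\tilde h,\bar e_a),\qquad \|\tilde h\|\lesssim\ep^2\|r_1\|+\ep^{-1}H .
\end{equation}

\medskip
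\noindent\emph{The wave action.} Let $r_+=\sum c_ae_a$, so that $r_1=r_++\bar r_+$. The number $\langle Br_+,\bar r_+\rangle$ is real. By \eqref{act} and \eqref{ca},
\[
\frac d{dt}\sum_a\frac{|c_a|^2}{\lambda_a}=-2\operatorname{Im}\sum_{a,b}\langle Be_a,e_b\rangle c_ac_b+O(\|\tilde h\|\,\|r_1\|).
\]
Both $e_a$ and $e_b$ have positive frequencies. By Proposition \ref{spec}(i), $\langle Be_a,e_b\rangle$ decays faster than any power of $a+b$, and so no derivative is lost.

Write $\langle B_1e_a,e_b\rangle=\sum_{|l|=1}B_{ab}^le^{il\cdot\vt}$ and set
\[
\mathcal N=\sum_a\frac{|c_a|^2}{\lambda_a}+2\ep\operatorname{Im}\sum_{a,b,l}\frac{B^l_{ab}\,e^{il\cdot\bl^\ep t}\,c_ac_b}{i(l\cdot\bl-\lambda_a-\lambda_b)} .
\]
The denominators are bounded below by (R4), so $\mathcal N\simeq\|r_1\|^2$. The terms of order $\ep$ cancel in its derivative, which leaves
\[
\dot{\mathcal N}\lesssim\ep^2\mathcal N+\ep^{-1}H\mathcal N^{1/2}.
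\]

For $t\le T_0\ep^{-2}$ we obtain $\|r_1\|\lesssim\ep^{-3}H$. Then $|b_1|\lesssim\ep^{-2}H$ and $|b_0|\lesssim\ep^{-4}H$. Since $\ep^{-4}H=o(\ep^{46})$, the bootstrap closes.
\end{proof}

\subsection{Step 6}

\begin{lemma}\label{compress}
Assume (H) and let $\varkappa>0$. There are a smooth solution $f$ in polar coordinates and a time $T$ with the following properties. The distances $\|f(0)-f_{\delta_*}\|_s$ and $\sup_{t\le T}\inf_{x_0}\|f(t)-f_{\delta_*}(\cdot+x_0)\|_3$ are less than $\eta/4$. The flow $X(x,t)$ of $V[f]$ satisfies $\min_x\pa_xX(x,T)\le\varkappa$.
\end{lemma}

\begin{proof}
For the solution of Proposition \ref{stab}, the particles obey
\[
\dot\ph=\nu+\ep v_1(\ph,\vt)+\ep^2v_2(\ph,\vt)+O_{C^1}(\ep^3),\qquad \vt=\bl^\ep t .
\]
Here $v_2$ equals $DV\,U_2+\frac12D^2V(U_1,U_1)$ plus a term independent of $\vt$.

Consider the harmonics $e^{i(n'\ph+l\cdot\vt)}$ with $n'$ even and $|l_1|+|l_2|\le2$. By (R1) and (R2), at $\delta_*$ the divisor $n'\nu+l\cdot\bl$ vanishes only for the constant and for $e^{\pm i(n\ph-\vt_1+\vt_2)}$. All the other divisors are bounded below. We can therefore choose $u_2$ so that $\chi=\ph+\ep u_1+\ep^2u_2$ satisfies
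\[
\dot\chi=\nu+\ep^2\nu_2+2\ep^2\operatorname{Re}\big(\fc\,e^{i(n\chi-\vt_1+\vt_2)}\big)+O_{C^1}(\ep^3).
\]
The number $\nu_2$ is continuous in $\delta$, and $\fc$ is the coefficient \eqref{c}.

The slow phase $\phi=n\chi-\vt_1+\vt_2$ then solves
\[
\dot\phi=\big[n(\nu+\ep^2\nu_2)-\lambda^\ep_1+\lambda^\ep_2\big]+2n\ep^2\operatorname{Re}(\fc\,e^{i\phi})+O_{C^1}(\ep^3),
\]
where $\lambda_1^\ep,\lambda_2^\ep$ are the components of $\bl^\ep$. The bracket is continuous in $\delta$ and equals $2\nu\Phi+O(\ep^2)$. By (R1), it vanishes at some $\delta(\ep)\to\delta_*$.

Take this value of $\delta$ and let $\ep\to0$. In the time $\ep^2t\in[0,T_0]$, the flow converges in $C^1$ to that of $\phi'=2n\operatorname{Re}(\fc\,e^{i\phi})$. By (R5), this equation has a sink, at which the derivative of the flow at time $T_0$ is $e^{-2n|\fc|T_0}$.

The changes of variable between $\chi$, $\ph$ and $x$ are uniformly bi-Lipschitz. It remains to take $T_0$ large, then $\ep$ small, and $T=T_0\ep^{-2}$.
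\end{proof}

We now add a short wave. We work in polar coordinates, with $f$ and $T$ as in Lemma \ref{compress}. Let $\varkappa_0\le\varkappa$ be the minimum of $\pa_xX(\cdot,T)$. Choose a smooth real function $\chi_0$ with $\|\chi_0\|_0=1$, supported where $\pa_xX(\cdot,T)\le2\varkappa_0$. For a large integer $\zeta$, put
\[
W_0=\tfrac12\eta\,\zeta^{-s-1}\chi_0(x)\sin\zeta x,
\]
and let $f^\zeta$ be the solution with datum $f(0)+\pa_xW_0$. For large $\zeta$ this datum is within $\eta$ of $f_{\delta_*}$ in $H^s$. In what follows $f$ and $T$ are fixed and $\zeta\to\infty$.

\medskip
\noindent\emph{Reduction to the linearized equation.} By \eqref{lin}, the difference $r=f^\zeta-f$ solves
\[
\pa_tr=-\pa_x(\bar V-\bar K)r,
\]
where the bars denote averages over the segment from $f$ to $f^\zeta$. Under (H), $\pa_x\bar V$ is bounded and $[\pa_x,\bar K]$ has kernel $O(|w|^{-\al})$. The $L^2$ energy estimate gives $\|r\|_0\lesssim\zeta^{-s}$.

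By interpolation with (H), $\|r\|_\sigma\lesssim\zeta^{\sigma-s}$ for $0\le\sigma\le s$. In particular $f^\zeta$ exists, and (H) applies to it, on all of $[0,T]$. Let $r_{\rm lin}$ solve the equation linearized at $f$, with datum $\pa_xW_0$. The same energy estimate yields
\begin{equation}\label{err}
\|r-r_{\rm lin}\|_0\lesssim\sup_t\|r\|_2^2\lesssim\zeta^{4-2s}=o(\zeta^{-s}).
\end{equation}

\medskip
\noindent\emph{The linearized solution.} Write $r_{\rm lin}=\pa_xP$, where $\pa_tP+V\pa_xP=K\pa_xP$ and $P(0)=W_0$. Then $W=P\circ X$ solves $\pa_tW=\tilde K\pa_xW$. The operator $\tilde K$ is the one in \eqref{lin}, written in the Lagrangian parametrization, so it is symmetric and of order $\al-1$.

It follows that $\tilde K\pa_x$ is skew-adjoint modulo order $\al-1$. Hence $\|W(t)\|_\sigma\lesssim\zeta^{\sigma-s-1}$ for every $\sigma$. Moreover, for any smooth weight $\varpi(x)$ and $i=0,1$,
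\[
\Big|\frac d{dt}\int\varpi\,|\pa_x^iW|^2\Big|\lesssim\|W\|^2_{i+(\al-1)/2}=o(\zeta^{2i-2s-2}).
\]
This is where $\al<1$ makes short waves follow the particles.

Take $\varpi=\pa_xX(\cdot,T)$ for $i=0$, and $\varpi=1/\pa_xX(\cdot,T)$ for $i=1$. With $\mathsf a=\eta\zeta^{-s}/\sqrt8$, a change of variables gives
\[
\|P(T)\|_0\le(1+o(1))\sqrt{2\varkappa_0}\,\frac{\mathsf a}\zeta,\qquad \|r_{\rm lin}(T)\|_0\ge(1-o(1))\frac{\mathsf a}{\sqrt{2\varkappa_0}} .
\]
The frequencies below $\zeta/8\varkappa_0$ therefore carry at most a third of the $L^2$ norm of $r_{\rm lin}(T)$. Together with \eqref{err}, this shows that for large $\zeta$
\[
\|r(T)\|_s\ge c_s\,\eta\,\varkappa^{-s-1/2},
\]
where $c_s>0$ depends only on $s$.

\begin{proof}[Proof of Theorems \ref{main} and \ref{main2}]
Hypothesis (H) gives $\|r(T)\|_s\le2N$. This contradicts the last inequality when $\varkappa$ is small. So (H) is false, which is the conclusion of Theorem \ref{main2} at every resonant amplitude.

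Let $\al\notin\mathcal E$ and $0\le\delta<\delta_0$. By Proposition \ref{dense} and Lemma \ref{vstates}, there is a resonant $\delta_*$ with $\|f_{\delta_*}-f_\delta\|_s<\eta/2$. Applying the result at $\delta_*$, with $\eta/2$ in place of $\eta$, proves Theorem \ref{main2}. The case $\delta=0$ is Theorem \ref{main}.
\end{proof}

\appendix

\section{The linear frequencies}

\begin{lemma}\label{freq}
For $0\le\al<1$ the sequence $\Lambda_a$, $a\ge1$, is strictly decreasing. For $0<\al<1$ the sequence $\omega_a$, $a\ge0$, with $\omega_0=0$, is strictly concave. For $a\ge3$ the ratio $\omega_a/\omega_2$ is a non-constant rational function of $\al$.
\end{lemma}

\begin{proof}
By \eqref{Lambda}, $\Lambda_{a+1}/\Lambda_a=(a+\al/2)/(a+1-\al/2)<1$. Hence $\omega_a/\omega_2$ is rational in $\al$. It equals $1$ at $\al=0$ and $a/2$ at $\al=1$. Next,
\[
d_a:=\omega_{a+1}-\omega_a=\kappa_\al\,\al\,\big(a+\tfrac12\big)\frac{\Gamma(a+\al/2)}{\Gamma(a+2-\al/2)}>0,\qquad \frac{d_{a+1}}{d_a}=1-\frac{(1-\al)(a+1)}{(a+\frac12)(a+2-\frac\al2)}<1 .
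\]
This proves concavity.
\end{proof}

\section{Analytic curves}

The continuation of a curve through its singular points is the device used in analytic bifurcation theory \cite{BT}.

\begin{lemma}\label{curve}
Let $\Phi$ be real analytic near $[\al_-,\al_+]\times[0,\delta_1]$, negative on $\al=\al_-$ and positive on $\al=\al_+$. Then $\{\Phi=0\}$ contains a path $\cC$ in the rectangle, from $\delta=0$ to $\delta=\delta_1$, with the following properties.
\begin{enumerate}
\item[(i)] A function that is analytic near the rectangle either vanishes on $\cC$ or has finitely many zeros on it.
\item[(ii)] If $\al$ is not constant on $\cC$, then $\delta\mapsto\Phi(\al,\delta)$ changes sign at all but finitely many points of $\cC$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the theorems of Weierstrass and Puiseux. Near each of its points, $\{\Phi=0\}$ is that point together with finitely many branches. Each branch has an injective analytic parametrization passing through the point. Away from the point, $\Phi$ vanishes to constant order along each branch. No branch lies in a line $\delta=\text{const}$, since $\Phi$ would then vanish on that whole line.

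Enlarge the $\delta$-interval slightly, so that its ends meet the zero set transversally at regular points. Follow the branches of odd order through the singular points. This yields finitely many paths with local analytic parametrizations. Each is closed or has both ends on the two extreme lines $\delta=\text{const}$.

A generic line $\delta=\text{const}$ meets these paths an odd number of times in total, because $\Phi$ changes sign between $\al_-$ and $\al_+$. A closed path, or a path that returns to the line it started from, is met an even number of times. So one path joins the two extreme lines. Let $\cC$ be a part of it that runs from $\delta=0$ to $\delta=\delta_1$ inside the rectangle.

Property (i) is the identity theorem along $\cC$. For (ii), outside a finite set $\cC$ is locally a graph over $\al$ along which $\Phi$ vanishes to odd order.
\end{proof}

\end{document}
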